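\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbf T}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{enonce}{}[section]
\newtheorem{theo}[enonce]{Theorem}
\newtheorem{cor}[enonce]{Corollary}
\newtheorem{prop}[enonce]{Proposition}
\newtheorem{lem}[enonce]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[enonce]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[enonce]{Remark}

\title{Polynomial integrals of compact Lorentzian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the polynomial first integrals of the geodesic flow of a non flat compact Lorentzian surface are generated by the energy and at most one other integral, of degree one or two. We also prove a version with a potential. This settles, in every degree and for smooth metrics, the Lorentzian form of the conjecture of Bolsinov, Kozlov and Fomenko on integrable tori.
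\end{abstract}

\section{Introduction}
A polynomial integral of a pseudo-Riemannian manifold $(M,g)$ is a function on $T^*M$, polynomial along the fibers, that is invariant under the geodesic flow. It is called trivial if it is a polynomial in the energy $H(\xi)=g^{-1}(\xi,\xi)$. Its homogeneous components are again integrals, also known as Killing tensors. Those of degree one are the Clairaut integrals of Killing fields. On a surface, those of degree two have a projective meaning. (All our surfaces are connected and without boundary, and all data are $C^\infty$.)

\begin{theo}[Darboux, see {\cite[Theorem 1.1]{Mounoud}}]\label{theo_darboux}
A metric $g$ on a surface has a non trivial, non degenerate quadratic integral if and only if it shares its unparametrized geodesics with a metric that is not a constant multiple of $g$.
\end{theo}

In the compact Lorentzian case these metrics are known. A Lorentzian torus is said to be of Liouville type if it is the quotient by a lattice of a metric $(h_1(x)+h_2(y))(dx^2-dy^2)$.

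\begin{theo}[Matveev \cite{Matveev}]\label{theo_matveev}
Up to a finite cover, a compact Lorentzian surface with a non trivial quadratic integral has a non zero Killing field or is of Liouville type.
\end{theo}

Whether integrals of higher degree provide new integrable tori is a classical question. For Riemannian tori, Kozlov and Denisova \cite{KD} and Bolsinov, Kozlov and Fomenko \cite{BKF} conjectured that they do not. This is proven in \cite{KD} when the conformal factor is a trigonometric polynomial, and Bialy and Mironov \cite{BM2} obtained partial results in degrees $3$ and $4$. In their list of open problems, Bolsinov, Matveev, Miranda and Tabachnikov state three forms of the conjecture, one for cubic integrals of geodesic flows and two for systems with a potential, and they raise the same questions in signature $(1,1)$, see \cite[Conjectures 3.2--3.4]{BMMT} and the discussion following them. In this signature we know of no general result beyond Theorem \ref{theo_matveev}, even in degree $3$. There is an additional difficulty: a Lorentzian torus need not be globally conformally flat, and its lightlike foliations may have holonomy and Reeb components.

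We answer the three Lorentzian questions. Our main result is the following.

\begin{theo}\label{theo_main}
Let $(M,g)$ be a non flat compact Lorentzian surface having a non trivial polynomial integral. Then the algebra of its polynomial integrals is generated by $H$ and one homogeneous integral of degree $1$ or $2$.
\end{theo}

\begin{cor}\label{cor_main}
A compact Lorentzian surface has a non trivial polynomial integral if and only if it is projectively equivalent to a metric that is not proportional to it. It has a polynomial integral of odd degree if and only if it has a non zero Killing field.
\end{cor}

In particular, Theorem \ref{theo_matveev} holds for integrals of any degree. In section \ref{sec_potential} we add a potential.

\begin{theo}\label{theo_potential}
Let $V$ be a function on a compact Lorentzian surface. If the Hamiltonian $\HH=H+V$ has a first integral $\Phi$ that is polynomial along the fibers and is not a polynomial in $\HH$, then it has such an integral of degree at most $2$. If the degree of $\Phi$ is odd, then it has one of degree $1$.
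\end{theo}

Our method resembles the use made by Mounoud \cite{Mounoud} of the pencil spanned by the energy and a quadratic integral, typically the square of a Clairaut integral. He studies a Lorentzian surface through the other members of this pencil, in particular the definite ones. For an integral $F$ of degree $2n$ we consider the pencil $F-sH^n$, and we let $s$ be complex. When $s$ is not real its zeros are non real directions, like the isotropic directions of a Riemannian metric, and they define closed complex $1$-forms. We recover an integral of low degree from the periods of these forms. The involution of section \ref{sec_liouville} plays the role of the generic reflections used in \cite{Mounoud}.

Several other ingredients have a history. The invariance of the extreme coefficients of $F$ is used by Kolokoltsov \cite{Kol} and Matveev \cite{Matveev}. Bialy and Mironov \cite{BM1} observed that the levels of $F$ give conservation laws and that its critical values along the fibers are Riemann invariants. Proposition \ref{prop_countable} is a counterpart of their maximum principle for complex Riemann invariants \cite{BM2}, and of a theorem of Bolsinov and Matveev on projectively equivalent metrics \cite[Theorem 1.12]{BoM}. The space of non real directions is the twistor space of LeBrun and Mason \cite{LM}. The behaviour of geodesics near a closed lightlike leaf was studied by Carri\`ere and Rozoy \cite{CR}.

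\section{The pencil given by a polynomial integral}
Until the end of section \ref{sec_liouville}, $\T$ is a non flat Lorentzian torus, oriented and time oriented, and $F$ is a non trivial homogeneous integral of even degree $2n$. Note that the square of a non zero integral of odd degree is non trivial.

\subsection{Sheets}
We choose a coframe $(\omega_+,\omega_-)$ such that $H(\xi_+\omega_++\xi_-\omega_-)=\xi_+\xi_-$. The lightlike foliations are $\F_\pm=\ker\omega_\pm$. The complex covectors satisfying $H=1$ are
\begin{equation}\label{eq_alpha}
\alpha=\lambda\,\omega_++\lambda^{-1}\omega_-,\qquad \lambda\in\C^*.
\end{equation}
Setting $v=\lambda^2$, we see $F$ as a function on $\T\times\C^*$:
$$F(z,v)=F_z(v)=\sum_{k=-n}^{n}c_k(z)v^k,$$
where the $c_k$ are real. A \emph{critical point} will always mean a point of $\T\times \C^*$ where $\partial_vF=0$, and a \emph{critical value} the value of $F$ at such a point. We denote by $p(z)\geq0$ and $q(z)\geq 0$ the orders of the poles of $F_z$ at $\infty$ and at $0$. Exchanging $\omega_+$ and $\omega_-$ exchanges $p$ and $q$, so each statement below has a mirror statement, which we use freely.

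Let $(x,y)$ be local coordinates such that $\omega_+=\rho_+dx$ and $\omega_-=\rho_-dy$. Put $w=\rho_+\rho_-$ and $u=\xi_x^2=\rho_+^2v$. Then $H=\xi_x\xi_y/w$, and the geodesics with $H=1$ are given by
\begin{equation}\label{eq_geod}
\frac{dx}{dy}=\frac wu,\qquad \frac{du}{dy}=2w_x.
\end{equation}
In the variables $(x,y,u)$ we have $F=\sum a_ku^k$ with $a_k=c_k\rho_+^{-2k}$. The invariance of $F$ reads
\begin{equation}\label{eq_transport}
uF_y+wF_x+2uw_xF_u=0,
\end{equation}
that is
\begin{equation}\label{eq_coef}
\partial_ya_{k-1}+w\,\partial_xa_k+2k\,w_xa_k=0\quad\text{for all }k.
\end{equation}

The set $\{p=q=0\}$ has empty interior. Otherwise, by \eqref{eq_coef}, some integral $F-cH^n$ with $c\in\R$ would vanish over an open set. It would then vanish over any convex normal neighborhood meeting this set, since it would vanish on an open subset of each fiber, and so it would vanish everywhere.

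A \emph{sheet} of level $s\in\C$ is a continuous function $z\mapsto v(z)$ such that $F(z,v(z))=s$. By \eqref{eq_alpha} it defines, locally and up to sign, a $1$-form $\alpha=u^{1/2}dx+wu^{-1/2}dy$. If the root $v(z)$ is simple, the sheet is smooth and \eqref{eq_transport} gives $uu_y+wu_x=2uw_x$. This says exactly that \emph{$\alpha$ is closed}.

Near a root of multiplicity $k$, the equation $F=s$ is equivalent to a monic polynomial equation of degree $k$ with coefficients smooth in $(z,s)$. The continuous roots of such an equation on convex sets are H\"older of exponent $1/k$, with uniform constants \cite[Chapter IV]{Malgrange}. We can therefore take locally uniform limits of simple sheets. The forms obtained are continuous, and their periods still depend only on homology classes.

Assume that $p$ is constant and positive on an open set. By \eqref{eq_coef} we have $\partial_ya_p=0$ there, so
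$$\eta_+=|c_p|^{-1/2p}\,\omega_+$$
is closed. Near $\lambda=\infty$ we can write $F=\epsilon_+\zeta_+^{2p}$, where $\epsilon_+$ is the sign of $c_p$ and $\zeta_+=|c_p|^{1/2p}\lambda+O(1/\lambda)$ is odd and holomorphic in $\lambda$. Over a compact set, and for $|\zeta|$ large, the equation $\zeta_+=\zeta$ defines a simple sheet, whose form is
\begin{equation}\label{eq_large}
\alpha_+(\zeta)=\zeta\,\eta_++O(1/\zeta).
\end{equation}
We define $\eta_-=|c_{-q}|^{-1/2q}\omega_-$, $\epsilon_-$, $\zeta_-$ and $\alpha_-(\zeta)$ in the same way near $\lambda=0$.

\subsection{The lightlike foliations}
We recall some facts on smooth oriented foliations of the torus, see \cite{HH}. If there is no closed leaf, all the leaves are dense. Otherwise the closed leaves are parallel essential circles, and their union is closed. We call \emph{bands} the components of its complement. A band is an open annulus, and each of its leaves spirals from the closed leaf at one end to the closed leaf at the other end.

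We will also use Szekeres' theorem \cite{Szekeres,Sergeraert}: a smooth local diffeomorphism $h$ of $[0,\varepsilon)$ such that $0<h(t)<t$ for $t>0$ is the time one map of a vector field that is $C^1$ on $[0,\varepsilon)$ and smooth on $(0,\varepsilon)$.

\begin{lem}\label{lem_band}
Let $U$ be a band of $\F_+$ and $\ell$ be the closed leaf at one of its ends. Then $p$ is constant on $U$, $p=0$ on $\ell$, and $c_0$ is constant on $\ell$. If $p=0$ on $U$, then $c_0$ is constant on $U$. If $p\geq1$ on $U$, then $\eta_+$ is determined on $U$ by the foliation, up to a constant factor, and the polynomial $\sum_{k\geq0}c_kv^k$, written in the variable $|c_p|^{1/p}v$, converges at this end to a polynomial $Q$ of degree $p$.
\end{lem}
\begin{proof}
We take coordinates $(t,y)\in[0,\varepsilon)\times\R/\Z$ on a collar of $\ell$, with $y$ constant on the leaves of $\F_-$. Thus $\omega_+=m(dt-f\,dy)$, where $m\neq0$ and $f$ are smooth and $f(0,y)=0$. We orient $y$ so that the holonomy is a contraction. Let $X$ be its Szekeres field, $\varphi^x$ the flow of $X$ and $\kappa=X'(0)$. For a small $t_0>0$, define $t(x,y)$ by $t_y=f(t,y)$ and $t(x,0)=\varphi^x(t_0)$. Then $t(x,y+1)=t(x+1,y)$, and $(x,y)$ are coordinates as above, with $\rho_+=mt_x$. The quotient $w/t_x$ is a smooth nowhere zero function of $(t,y)$.

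Let $x\in[0,5]$ and $y\geq0$. The function $\partial_x\log|t_x|$ is equal to $X'(t)$ when $y$ is an integer, so it is bounded. Hence $w_x=O(w)$, and $w(x,y)$ is comparable to $w(0,y)$. As the strip $0\leq x<1$ embeds in $\T$, whose area is finite, $w(0,y)$ is integrable on $[0,\infty)$. Moreover
$$\partial_y\partial_x^2\log|t_x|=f_{ttt}t_x^2+f_{tt}t_{xx}=O(w),$$
so $\partial_x^2\log|t_x|$ is bounded and $w_{xx}=O(w)$. Consequently, on the box $(x,u)\in[0,5]\times[\frac12,3]$, the $C^1$ norm of the right hand side of \eqref{eq_geod} is an integrable function of $y$. For $y_0$ large, the transition maps of \eqref{eq_geod} from time $y$ back to time $y_0$ are therefore defined on $[1,4]\times[1,2]$, and they converge uniformly as $y\to\infty$. Since $F$ is invariant, $F(x,y,u)$ also converges uniformly on this box. So each $a_k(x,y)$ converges uniformly to a function $A_k(x)$, and $A_k(x+1)=A_k(x)$.

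Let us see that $A_k$ is constant for $k\geq0$. We have $a_k=b_k(t,y)\,t_x^{-2k}$, where $b_k=c_km^{-2k}$ is smooth up to $t=0$. For an integer $N$, put $\delta_N=t_x(1,N)$ and
$$B_N(r)=\delta_N^{-2k}\,b_k\big(t(1,N)+\delta_Nr,\,0\big).$$
As $N\to\infty$ we have $\delta_N\to0$ and $t_x(x,N)/\delta_N\to e^{\kappa(x-1)}$. Hence, at the point $r(x)=\int_0^{x-1}e^{\kappa\tau}d\tau$, $B_N$ converges to $A_k(x)e^{2k\kappa(x-1)}$. The derivative of order $2k+1$ of $B_N$ is $O(\delta_N)$, so this limit is a polynomial in $r$. Thus $A_k$ is a polynomial in $x$ if $\kappa=0$, and a Laurent polynomial in $e^{\kappa x}$ otherwise. Being periodic, it is constant.

As $c_k=a_k(mt_x)^{2k}$, we obtain $c_k=0$ on $\ell$ for $k>0$, and $c_0=A_0$ on $\ell$. Every leaf of $U$ enters the collar, so $dx$ extends to a closed form defining $\F_+$ on $U$. If $k$ is the maximum of $p$ on $U$, then $a_k$ is constant along the leaves by \eqref{eq_coef}, hence equal to $A_k$ on all of $U$. The remaining assertions follow.
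\end{proof}

\begin{prop}\label{prop_foliation}
If $\F_+$ has no band, then $p$ is constant. If it has a band, then $p$ vanishes on all the closed leaves. The set
$$S=\{c_0(z)\,|\ p(z)=0\ \text{or}\ q(z)=0\}$$
is a compact subset of $\R$ of measure zero.
\end{prop}
\begin{proof}
If the leaves are dense, the first assertion follows from $\partial_ya_k=0$, where $k=\max p$. This also shows that $c_0$ is constant if $p=0$.

Next, let $A$ be either $\T$ or a compact annulus, and assume that $A$ is a union of closed leaves. Let $k=\max_Ap$. Near a leaf we can take $y\in\R/\Z$. Then $a_k$ depends only on $x$, and integrating \eqref{eq_coef} in $y$ we find that
\begin{equation}\label{eq_closed}
a_k(x)\Big(\oint w(x,y)\,dy\Big)^{2k}\ \text{is independent of }x.
\end{equation}
Hence $p$ is constant on $A$. This completes the case without bands. If there is a band, Lemma \ref{lem_band} and continuity show that $p=0$ on the boundary of the union of the closed leaves. By \eqref{eq_closed}, $p=0$ on the interior of this union too.

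It remains to see that $c_0(\{p=0\})$ has measure zero when there are closed leaves and $p$ vanishes on them. The same arguments show that $c_0$ is constant on each closed leaf. The isolated closed leaves and the bands where $p=0$ give countably many values. Let $\ell=\{x=0\}$ be a non isolated closed leaf. Then $\partial_xa_0$ is constant along $\ell$. Moreover $a_{-1}$ is periodic along $\ell$, because the holonomy has derivative $1$. Integrating \eqref{eq_coef} for $k=0$ along $\ell$ gives $\partial_xa_0=0$. So $dc_0=0$ on $\ell$, and we conclude by Sard's theorem.
\end{proof}

We set $K_+=\emptyset$ if $p$ is constant. Otherwise $K_+$ is the union of the closed leaves of $\F_+$. In both cases $p$ is constant on each component of $\T\smallsetminus K_+$. We define $K_-$ likewise, and $K=K_+\cup K_-$.

\begin{rema}\label{rem_eta}
If $\F_+$ has no band and $p\geq1$, then $\eta_+$ is again independent of $F$ up to a constant factor. If the leaves are dense it is determined by the foliation. If they are closed it is proportional to $(\oint w\,dy)\,dx$, by \eqref{eq_closed}.
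\end{rema}

\subsection{Critical values}
Let $\varepsilon>0$. As $c_k=0$ on $K_+$ for $k>0$, for every large $R$ there is an open neighborhood $A$ of $K_+$ such that
\begin{equation}\label{eq_barrier}
\dist(F,S)<\varepsilon\quad\text{on}\quad \big(A\times\{|v|=R\}\big)\cup\big(\{p=0\}\times\{|v|\geq R\}\big).
\end{equation}
We fix a countable set $E\subset\C$ containing:
\begin{itemize}
\item the values $Q(u)$ at the zeros of $uQ'(u)$, for all the polynomials $Q$ given by Lemma \ref{lem_band} and its mirror;
\item the critical values of $F_z$, for all $z$ in some countable dense subset of $\T$.
\end{itemize}

\begin{lem}\label{lem_proper}
Let $Z\subset\T\times\C^*$ be a connected set such that $\dist(F(Z),S)>0$. Any sequence of critical points of $Z$ has a subsequence that converges in $\T\times\C^*$, or along which $F$ converges to a point of $E$.
\end{lem}
\begin{proof}
We can assume that the sequence $(z_i,v_i)$ satisfies $z_i\to z$ and $v_i\to\infty$. We apply \eqref{eq_barrier} with $\varepsilon=\dist(F(Z),S)$. It gives $p(z_i)\geq1$ for large $i$. Critical points are locally bounded where $p$ is constant and positive, so $z\in K_+$.

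All the bands but finitely many are contained in $A$. If $U$ is such a band, $Z$ does not meet the boundary of $U\times\{|v|>R\}$, so it is contained in this set or disjoint from it. Hence the $z_i$ lie in finitely many bands, and we can assume that they tend to one end of one band. The terms of negative degree of $F$ and of $v\partial_vF$ tend to $0$. With $u_i=|c_p(z_i)|^{1/p}v_i$, Lemma \ref{lem_band} gives
$$F(z_i,v_i)=Q_i(u_i)+o(1),\qquad u_iQ_i'(u_i)=o(1),$$
where $Q_i\to Q$ and all these polynomials have degree $p$. So a subsequence of $(u_i)$ converges to a zero of $uQ'(u)$.
\end{proof}

\begin{lem}\label{lem_persist}
Let $v_0\notin\R$ be a multiple root of $F_{z_0}=s_0$, with $s_0\notin S$. Assume that there are $s_i\to s_0$ and a neighborhood of $(z_0,v_0)$ containing no critical point of value $s_i$. Then $s_0\in E$.
\end{lem}
\begin{proof}
As $s_0\notin S$, $F_{z_0}$ is not constant. Over a small disc $D$ centered at $z_0$, the roots of $F=s_i$ close to $v_0$ form at least two disjoint simple sheets $\lambda_i^2$ and $\lambda_i'^2$, where $\lambda_i$ and $\lambda_i'$ are close to the same square root of $v_0$. Along a subsequence they converge uniformly to H\"older functions $\lambda$ and $\lambda'$, equal at $z_0$. The difference of the corresponding closed forms is
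$$\alpha-\alpha'=(\lambda-\lambda')\,\theta,\qquad\theta=\omega_+-\frac{\omega_-}{\lambda\lambda'}.$$
Since $\lambda\lambda'$ is close to $v_0$, the real and imaginary parts of $\theta$ are independent. By the theorem of Korn and Lichtenstein on isothermal coordinates for H\"older metrics \cite{Chern}, we have $\theta=m\,d\chi$ near $z_0$, where $\chi$ is a complex valued $C^1$ chart and $m$ is continuous and nowhere zero. By Morera's theorem, $(\lambda-\lambda')m$ is a holomorphic function of $\chi$.

If $z_0$ were an isolated zero, $\lambda-\lambda'$ would have a non zero winding number around $z_0$. This is impossible for a uniform limit of functions that do not vanish on $D$. Thus $\lambda=\lambda'$ near $z_0$, and $s_0$ is a critical value of $F_z$ for all $z$ close to $z_0$.
\end{proof}

\begin{prop}\label{prop_countable}
The set of non real critical values is countable.
\end{prop}
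\begin{proof}
Let $\Omega=\{\im s>\varepsilon\}$ with $\varepsilon>0$, and let $Z$ be one of the countably many components of the open set $F^{-1}(\Omega)$. Let $\Delta$ be the closure in $\Omega$ of the set of values of the critical points of $Z$. It is bounded, by Lemma \ref{lem_proper}. Let $s_0\in\Omega$ be a boundary point of $\Delta$. By Lemma \ref{lem_proper}, either $s_0\in E$ or $s_0$ is the value of a critical point $(z_0,v_0)\in Z$. In the second case $v_0$ is not real, and $s_0\in E$ by Lemma \ref{lem_persist}.

The boundary of $\Delta$ is thus countable, so it does not disconnect $\Omega$. As $\Delta\neq\Omega$, the interior of $\Delta$ is empty and $\Delta$ is countable. We conclude by letting $\varepsilon\to0$ and by complex conjugation.
\end{proof}

\subsection{Caustics}
\begin{defi}
A real number $s$ is \emph{generic} if it is not in $S\cup E$, if it is a regular value of the restriction of $F$ to the $3$-manifold $\T\times\R^*$, and if the line $s+i\R$ contains no non real critical value. A \emph{caustic} is the projection on $\T$ of a component of the set of critical points having a given generic value.
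\end{defi}
Almost every real number is generic.

\begin{lem}\label{lem_fold}
At a critical point whose value $s$ is generic, $v$ is real and $\partial_v^2F\neq0$. The components of the set of critical points of value $s$ are circles. The caustics are immersed closed curves, transverse to $\F_+$ and $\F_-$.
\end{lem}
\begin{proof}
Lemma \ref{lem_persist}, applied to a sequence of $s+i\R$, shows that $v$ is real. Denote the point by $(z_0,u_0)$ in local coordinates, and let $D=u_0\partial_y+w(z_0)\partial_x$. At this point \eqref{eq_transport} gives $DF=0$, and so $F_y\neq0$ because $s$ is a regular value.

Suppose that $u_0$ is a root of multiplicity $k\geq3$. Differentiating \eqref{eq_transport} with respect to $u$, we get $DF_u=-F_y\neq0$. Hence
$$\varepsilon^{-k}\big(F(z_0\pm\varepsilon^{k-1}D,\,u_0+\varepsilon r)-s\big)\longrightarrow ar^k\pm br\qquad(\varepsilon\to0),$$
locally uniformly in $r\in\C$, with $a,b\in\R^*$. For at least one choice of sign, the limit has a non degenerate critical point with non real value. Following it as $\varepsilon$ varies, we obtain uncountably many non real critical values of $F$. This contradicts Proposition \ref{prop_countable}.

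So $F_{uu}\neq0$. Near $z_0$, the critical point close to $u_0$ and its value are then smooth functions of $z$. The differential of the value is non zero, and its kernel is spanned by $D$, which is not lightlike. Finally, the components are compact by Lemma \ref{lem_proper}.
\end{proof}

The next proposition is the main step of the proof.

\begin{prop}\label{prop_caustic}
A caustic $c$ does not meet $K$. Along $c$ we have $p=q\geq1$ and $\epsilon_+=\epsilon_-$, and for $|\zeta|$ large
$$\int_c\alpha_+(\zeta)=\pm\int_c\alpha_-(\zeta).$$
In particular $\int_c\eta_+=\pm\int_c\eta_-$, and these periods are not zero.
\end{prop}
\begin{proof}
Let $s$ be the corresponding generic value. We thicken $c$ into an immersed annulus, on which the critical value is a submersion $r$, with $c=\{r=s\}$. Near the critical points we have $F=r(z)\pm\chi(z,v)^2$, where $\chi$ is a local holomorphic coordinate on the fiber. For $s'$ close to $s$ with $\im s'\geq0$, the two determinations of $\sqrt{s'-r}$ give two sheets over the annulus. They are simple and disjoint when $\im s'>0$. We define their forms with the same determination of $\sqrt v$.

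The periods of these two forms over $c$ are holomorphic in $s'$ and continuous up to the real axis. When $s'$ is real they can be computed on the curve $\{r=s'\}$, where the two forms agree. So the two periods are equal for all $s'$.

We now follow these two loops of roots over $c$ along the ray $s'=s+it$, $t>0$. The roots stay simple, since $s$ is generic. Let us see that they do not escape in finite time. We apply \eqref{eq_barrier} with $\varepsilon=\dist(s,S)$ and with $R$ greater than the initial values of $|v|$. Over $A$ our roots cannot cross $\{|v|=R\}$. Over the compact set $\T\smallsetminus A$ all the roots are bounded as long as $t$ is. The mirror argument keeps them away from $0$. So the two loops are defined for all $t$, and by analytic continuation their periods remain equal.

When $t$ is large no root has modulus $1$, so each loop tends uniformly to $\infty$ or to $0$. A loop cannot tend to $\infty$ over a point where $p=0$. Hence, if a loop tends to $\infty$, then $c$ avoids $K_+$, $p\geq1$ along $c$, and the loop is given by $\alpha_+(\zeta)$ with $\epsilon_+\zeta^{2p}=s+it$. By \eqref{eq_large} its period is equivalent to $\zeta\int_c\eta_+$, and $\int_c\eta_+\neq0$ because $c$ is transverse to $\F_+$. Two distinct loops of this kind correspond to values of $\zeta$ whose ratio is a fixed root of unity other than $1$, so their periods differ. The same holds for loops tending to $0$.

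Therefore one loop is given by $\alpha_+(\zeta)$, the other by $\alpha_-(\zeta')$, and $c$ avoids $K$. We have
$$\epsilon_+\zeta^{2p}=\epsilon_-\zeta'^{2q}=s+it,\qquad \frac{\zeta'}{\zeta}\longrightarrow\frac{\int_c\eta_+}{\int_c\eta_-}\in\R^*.$$
This forces $p=q$. Then $\zeta'/\zeta$ is a constant root of unity. It is real, so $\zeta'=\pm\zeta$ and $\epsilon_+=\epsilon_-$. The announced identity holds along a curve of values of $\zeta$, hence for all large $\zeta$.
\end{proof}

\begin{rema}
The last step uses the signature in an essential way, through the fact that $\eta_+$ and $\eta_-$ are real. We claim nothing about Riemannian tori.
\end{rema}

\begin{lem}\label{lem_nocaustic}
Let $W$ be a connected open set that meets no caustic and on which $p$ is constant and positive. Then, on $W$, $F$ is a function of $|c_p|^{1/p}v$ alone, the form $|c_p|^{1/2p}\omega_-$ is closed, and $g$ is flat.
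\end{lem}
\begin{proof}
We use coordinates such that $dx=\eta_+$, so that $u=|c_p|^{1/p}v$ and $a_p=\pm1$. On a dense open subset of $W$, the order of $F_u$ at $u=0$ is locally constant, and the critical points have locally constant multiplicities and depend smoothly on $z$. Their values are non real or non generic, so they are locally constant. If $q=0$ on an open set, $a_0$ is also locally constant there, as its values are in $S$.

It follows that $F_x/F_u$ and $F_y/F_u$ have no pole in $\C^*$, are bounded at $u=\infty$ and vanish at $u=0$. So $F_x=F_y=0$, and \eqref{eq_transport} gives $w_x=0$. This means that $w\,dy=|c_p|^{1/2p}\omega_-$ is closed, and it implies that $g$ is flat.
\end{proof}

\begin{prop}\label{prop_K}
Caustics exist. The sets $K_+$ and $K_-$ are disjoint, and all their leaves are parallel. We have $p\geq1$ outside $K_+$ and $q\geq1$ outside $K_-$. In particular, $K_\pm$ is empty if and only if $\F_\pm$ has no band.
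\end{prop}
\begin{proof}
The open set where $p+q\geq1$ is dense and $g$ is not flat, so Lemma \ref{lem_nocaustic} shows that caustics exist. By Proposition \ref{prop_caustic}, neither $p$ nor $q$ vanishes identically. This settles the case $K=\emptyset$.

Let $U$ be a band of $\F_+$ where $p\geq1$. We claim that \emph{every neighborhood of an end of $U$ meets a caustic}. Otherwise $|c_p|^{1/2p}\omega_-$ is closed near this end. But its period over the circle $\{t=t_0\}$ of the collar is not zero, and it tends to zero with $t_0$, because $c_p$ does.

If $K_+\neq\emptyset$, such a band exists, and it contains a caustic $c$. As $\int_c\eta_+\neq0$, the class of $c$ is a non zero multiple of the class of the leaves of $K_+$. Since $c$ avoids $K_-$, the leaves of $K_-$ and of $K_+$ have intersection number zero. All their intersections would have the same sign, so they are disjoint and parallel.

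Let us see that $p$ and $q$ have no common zero $z$. Such a point would lie in $K$, say on a leaf $\ell\subset K_+$. Then $q=0$ on a neighborhood $W$ of $\ell$, so $W$ meets no caustic. On each side, either $\ell$ is the end of a band, or $\ell$ and another closed leaf bound an annulus contained in $W$. In both cases the claim shows that $p=0$ near $\ell$. This is impossible, as $\{p=q=0\}$ has empty interior.

Finally, suppose that $p=0$ on a band $U$ of $\F_+$. Then $q$ is constant and positive on the closure of $U$, and $U$ meets no caustic. By the mirror of Lemma \ref{lem_nocaustic}, the form $|c_{-q}|^{1/2q}\omega_+$ is closed on $U$. It is smooth up to the boundary, and its period is zero over a boundary leaf but not over a closed transversal of $U$. This is a contradiction.
\end{proof}

\section{Integrals of degree one and two}
Let $W$ be a component of $\T\smallsetminus K$. It is an essential annulus or the whole torus, and $p$ and $q$ are positive constants on it. If $s$ is neither real nor a critical value, the roots of $F=s$ form a covering of $W$. This covering is trivial. Indeed, the critical values over a given loop form a compact set whose non real part is countable. So $s$ can be moved to infinity in its half-plane without meeting them, and there the roots are given by $\alpha_\pm(\zeta)$. Each sheet takes its values in one of the half-planes $\{\pm\im v>0\}$, so its form is globally defined on $W$, up to sign.

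If $s$ is generic, the sheets of level $s\pm it$ converge, as $t\to0^+$, to sheets of level $s$ over $W$. We call them the sheets of level $s\pm i0$. By Lemma \ref{lem_fold}, the set of points where such a sheet is a multiple root is a locally finite union of disjoint embedded caustics. Indeed, the graph of the sheet meets each circle of critical points in a set that is open and closed in that circle.

We will build integrals fiber by fiber, with the help of the following lemma.

\begin{lem}\label{lem_extend}
Let $z\in W$ and let $\Delta\subset\C$ be a compact set with $\Delta\smallsetminus\R$ countable. Let $\phi$ be a holomorphic function on $\{\lambda\in\C^*\,|\ F_z(\lambda^2)\notin\R\cup\Delta\}$, bounded near each point of $\C^*$. Assume that for every generic $s$, at every simple root of $F_z(\lambda^2)=s$, the limits of $\phi$ along the levels $s+it$ and $s-it$ exist and are equal. Then $\phi$ extends holomorphically to $\C^*$.
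\end{lem}
\begin{proof}
Closed countable sets are removable for bounded holomorphic functions. It is thus enough to extend $\phi$ near a point where $F_z(\lambda^2)$ is real and is a local coordinate. There it follows from Morera's theorem and dominated convergence.
\end{proof}

\subsection{Tori with a band, construction of a Killing field}\label{sec_killing}
\begin{prop}\label{prop_killing}
Assume that $K\neq\emptyset$, and let $\gamma$ be the homology class of one of its leaves. Put $C_+=|c_p|^{1/2p}\int_\gamma\eta_+$ on each component of $\T\smallsetminus K_+$, the period being computed in this component, and $C_+=0$ on $K_+$. Define $C_-$ likewise. Then $C=C_+\xi_++C_-\xi_-$ is the Clairaut integral of a non zero Killing field.
\end{prop}
\begin{proof}
On each component of $\T\smallsetminus K_+$, and for $\lambda$ near $\infty$, we set
$$L_+(z,\lambda)=\int_\gamma\alpha_+(\zeta)\quad\text{evaluated at}\quad\zeta=\zeta_+(z,\lambda).$$
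It is a Laurent series $C_+\lambda+O(1/\lambda)$ with smooth real coefficients. It is locally a function of $F$, so it is invariant under the geodesic flow. We define $L_-$ near $\lambda=0$ on $\T\smallsetminus K_-$ in the same way. These two open sets cover $\T$, and $C_\pm$ is not identically zero if $K_\pm\neq\emptyset$. It is therefore enough to prove that $L_\pm=C_+\lambda+C_-\lambda^{-1}$ on $\T\smallsetminus K$ and on the interior of $K_\mp$. By density, $L_+$ and $L_-$ then define a smooth linear integral on $\T$. Its coefficient of $\xi_\pm$ vanishes on $K_\pm$, because $C_\pm$ tends to $0$ at the ends of the bands.

The interior of $K_-$ meets no caustic. By Lemma \ref{lem_nocaustic}, the forms $\alpha_+(\zeta)$ read there $a\,\eta_++a^{-1}|c_p|^{1/2p}\omega_-$, where $a=|c_p|^{1/2p}\lambda$ is constant. Integrating over a closed leaf of $\F_-$ gives $L_+=C_+\lambda$. The interior of $K_+$ is symmetric.

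Let now $z$ be a point of a component $W$ of $\T\smallsetminus K$, and $c\subset W$ be a loop of class $\gamma$ through $z$. Let $\Delta$ be the set of critical values over $c$. When $F_z(\lambda^2)\notin\R\cup\Delta$, we denote by $L(\lambda)$ the period over $c$ of the form obtained by following the root $\lambda$. This function is odd, holomorphic and bounded near each point of $\C^*$. It agrees with $L_+$ near $\infty$ and with $L_-$ near $0$.

Let $s$ be generic, and consider the sheets of levels $s+i0$ and $s-i0$ through a given simple root at $z$. They agree on the component containing $z$ of the set where the first one is simple. The caustics are essential in $W$ by Proposition \ref{prop_caustic}, so this component is an annulus containing a loop of class $\gamma$. The two periods are therefore equal. By Lemma \ref{lem_extend}, $L$ is holomorphic on $\C^*$. Its behaviour at $0$ and $\infty$ gives $L=C_+\lambda+C_-\lambda^{-1}$.
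\end{proof}

\subsection{Tori without bands, construction of a quadratic integral}\label{sec_liouville}
We assume here that $K=\emptyset$. By Propositions \ref{prop_caustic} and \ref{prop_K}, $p=q\geq1$ and $\epsilon_+=\epsilon_-$. The closed forms $dx=\eta_+$ and $dy=\eta_-$ identify $\T$ with a quotient of $\R^2$ by a lattice.

We consider sheets over $\T$ whose level is either non real and non critical, or $s\pm i0$ with $s$ generic. For such a sheet $j$ and a caustic $c$, we denote by $J_c(j)$ the square of the period of its form over $c$. Recall that the homology class of $c$ is not zero.

\begin{lem}\label{lem_area}
Let $j$ and $j'$ be two sheets with values in the same closed half-plane $\{\pm\im v\geq0\}$. If $J_c(j)=J_c(j')$ for some caustic $c$, then at each point $j$ and $j'$ are equal or are both real.
\end{lem}
\begin{proof}
Up to conjugation, $j=\lambda^2$ and $j'=\lambda'^2$ with $\lambda$ and $\lambda'$ in the closed first quadrant. For one choice of sign, the closed form $\beta=\alpha\pm\alpha'$ has period zero over $c$. So $\int_\T\beta\wedge\bar\beta=0$, by Riemann's bilinear relation. But
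$$\beta\wedge\bar\beta=\pm2i\,|\lambda\pm\lambda'|^2\,\frac{\im(\lambda\lambda')}{|\lambda\lambda'|^2}\ \omega_+\wedge\omega_-$$
and $\im(\lambda\lambda')\geq0$. Hence at each point $\lambda=\lambda'$ or $\lambda\lambda'$ is real. In the second case $\lambda$ and $\lambda'$ are both real or both imaginary.
\end{proof}

\begin{prop}\label{prop_liouville}
There is a function $b$ on $\T$ such that $G=\xi_x^2+\xi_y^2+bH$ is an integral. The torus $\T$ is of Liouville type.
\end{prop}
\begin{proof}
Let $j$ be a sheet of non real, non critical level $s$. There is another sheet $\sigma j$ of level $s$ such that $J_c(\sigma j)=J_c(j)$ for every caustic $c$. For large $s$ this is Proposition \ref{prop_caustic}, which pairs $\alpha_+(\zeta)$ with $\alpha_-(\zeta)$. The general case follows by analytic continuation. By Lemma \ref{lem_area}, $j$ and $\sigma j$ lie in opposite half-planes and $\sigma j$ is unique. Thus $\sigma$ is an involution, it depends holomorphically on $s$ and it commutes with conjugation. It passes to the limit to the levels $s\pm i0$.

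Let $j^+$ and $j^-$ be sheets of levels $s+i0$ and $s-i0$ through the same simple root at some point. We claim that \emph{the unordered pairs $\{j^+,\sigma j^+\}$ and $\{j^-,\sigma j^-\}$ take the same values at each point of $\T$}.

Suppose first that $j^+$ is real somewhere. If it is everywhere simple then it is everywhere real, and otherwise it is real along a caustic. In both cases $J_c(j^+)$ is real for some caustic $c$. We apply Lemma \ref{lem_area} to $j^+$ and $\overline{\sigma j^+}$. It shows that at each point $j^+$ and $\sigma j^+$ are conjugate or are both real. So $\overline{j^+}$ and $\overline{\sigma j^+}$, which are sheets of level $s-i0$ exchanged by $\sigma$, take the same pair of values as $j^+$ and $\sigma j^+$. One of them passes through the given simple root, so it is $j^-$. This proves the claim in this case. It also shows that a sheet is real somewhere if and only if its image by $\sigma$ is.

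Suppose now that $j^+$ is nowhere real. Then it is everywhere simple, so $j^+=j^-$. The sheets $\sigma j^+$ and $\sigma j^-$ are nowhere real, lie in the same half-plane and have the same $J_c$. They are equal by Lemma \ref{lem_area}, and the claim is proven.

We fix $z_0\in\T$ and set
$$G_0(z,v)=j(z_0)+(\sigma j)(z_0),$$
where $j$ is the sheet through $(z,v)$. By the claim and Lemma \ref{lem_extend}, $G_0(z,\cdot)$ extends holomorphically to $\C^*$. Near $v=\infty$ and $v=0$ it is a fixed holomorphic function of $\zeta_+$, respectively $\zeta_-$, of the form $k\zeta_\pm^2+O(1)$ with $k=|c_p(z_0)|^{-1/p}$. Hence $G_0/k=\xi_x^2+\xi_y^2+b(z)$ on $\{H=1\}$. The same description shows that $G_0$ is real, smooth and invariant for large real $\lambda$. So $G$ is an integral.

For $G$, equations \eqref{eq_coef} read $b_y=-2w_x$ and $b_x=-2w_y$. Thus $w_{xx}=w_{yy}$, and $w=h_1(x+y)+h_2(x-y)$.
\end{proof}

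\subsection{Compact surfaces, proof of Theorem \ref{theo_main}}\label{sec_proof}
Let $\T\to M$ be a finite regular cover that is oriented and time oriented. By Propositions \ref{prop_killing} and \ref{prop_liouville}, $\T$ has a non trivial homogeneous integral of degree $1$ or $2$.

\begin{lem}\label{lem_generate}
Let $I$ be a non trivial homogeneous integral of $\T$ of degree $d\in\{1,2\}$. Any homogeneous integral $P$ whose degree is a multiple of $d$ is a polynomial in $H$ and $I$.
\end{lem}
\begin{proof}
Let $U$ be a band of $\F_+$ if there is one, and $U=\T$ otherwise. Assume that $P$ is not trivial. By Proposition \ref{prop_K} applied to $P^2$ and $I^2$, the leading terms of $P$ and $I$ over $U$ are $f\lambda^m$ and $h\lambda^d$, where $m\geq1$ and $f$, $h$ do not vanish. By parity $d$ divides $m$. By Lemma \ref{lem_band} and Remark \ref{rem_eta}, the forms $|f|^{-1/m}\omega_+$ and $|h|^{-1/d}\omega_+$ differ by a constant factor. So $f=a\,h^{m/d}$ with $a\in\R$. Subtracting $aI^{m/d}H^{(\deg P-m)/2}$ from $P$ lowers $m$, and we conclude by induction.
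\end{proof}

Assume that $\T$ has a non zero homogeneous integral $P$ of odd degree and that its lightlike foliations have no band. By Lemma \ref{lem_generate}, on $\{H=1\}$ the function $P^2$ is a polynomial of odd degree in $G$. This polynomial has a real root $a$ of odd multiplicity. On each fiber all the zeros of $G-a$ in $\C^*$ are then multiple, so $b-a=\pm2w$, that is
\begin{equation}\label{eq_square}
G-aH=(\xi_x\pm\xi_y)^2.
\end{equation}
Thus $\xi_x\pm\xi_y$ is an integral, and $\T$ has a non zero Killing field.

It follows that the algebra of polynomial integrals of $\T$ is $\R[H,C]$ if there is a non zero Clairaut integral $C$, and is $\R[H,G]$ otherwise. The integrals of $M$ are those invariant under the deck group. In the first case this group sends $C$ to $\pm C$, and the invariant algebra is $\R[H,C]$ or $\R[H,C^2]$. In the second case a deck transformation sends $G$ to $aG+a'H$, and $a>0$ because $G$ is positive on the non zero lightlike covectors. As the transformation has finite order, it fixes $G$. Theorem \ref{theo_main} is proven.

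\begin{proof}[Proof of Corollary \ref{cor_main}]
A flat compact Lorentzian surface is complete \cite{Carriere}, so it is a quotient of the Minkowski plane. Since the action is free, the linear holonomy is trivial or generated by one reflection. Hence there is a non zero parallel vector field. Together with Theorem \ref{theo_main}, this proves the assertion on odd degrees. It also shows that a non trivial polynomial integral always gives a non trivial quadratic one, say $I$. For small $t\neq0$ the integral $H+tI$ is non degenerate, and Theorem \ref{theo_darboux} gives the first assertion.
\end{proof}

\subsection{Potentials, proof of Theorem \ref{theo_potential}}\label{sec_potential}
By what precedes we can assume that $V$ is not constant. The even and odd parts of $\Phi$ are integrals, so we can also assume that $\Phi$ is even or odd, and that it is odd if its degree is. For $e>\max V$, Maupertuis' principle shows that the restriction of $\Phi$ to $\{\HH=e\}$ defines a homogeneous integral $\Phi_e$ of the metric $g_e=(e-V)g$. In lightlike coordinates, where this level is $\xi_x\xi_y=(e-V)w$, $\Phi_e$ is a Laurent polynomial in $\xi_x$ whose coefficients are polynomials in $e$. As $\Phi$ is not a polynomial in $\HH$, $\Phi_e$ is trivial for finitely many $e$ at most.

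Suppose that three of the metrics $g_e$ are flat. On the universal cover we write one of them $g_{e_0}=dx\,dy$. The others are $(1+tf)\,dx\,dy$, with $f=1/(e_0-V)$ and $t=e-e_0$. Flatness gives $(1+tf)f_{xy}=tf_xf_y$ for two values of $t$, so $f_{xy}=f_xf_y=0$. Thus $V$ depends on one variable only, say $x$. The linear holonomy cannot exchange the lightlike directions, so it is trivial, and $\xi_y$ is a linear integral.

Otherwise, for all but finitely many $e>\max V$, Theorem \ref{theo_main} provides a generator $I_e$, of degree $1$ if $\Phi$ is odd. Let $B_e$ be $I_e$ if this integral is linear, and its trace free part if it is quadratic. We claim that, up to constant factors, the $B_e$ form a countable set.

We work on the cover $\T$. The lightlike foliations do not depend on $e$. By Lemma \ref{lem_band} and Remark \ref{rem_eta}, neither does $\eta_+$, up to locally constant factors, except possibly if all the leaves of $\F_+$ are closed. In that case put $\tau_0(x)=\oint w\,dy$ and $\tau_1(x)=\oint Vw\,dy$. Apart from finitely many $e$, the leading term of $\Phi_e^2$ is $a_p(x,e)\xi_x^{2p}$ for a fixed $p\geq1$. By \eqref{eq_closed},
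$$a_p(x,e)\,\big(e\tau_0(x)-\tau_1(x)\big)^{2p}$$
is a non zero polynomial in $e$ that does not depend on $x$. It vanishes at $\tau_1(x)/\tau_0(x)$, so this ratio is constant, and $\eta_+$ is proportional to $\tau_0\,dx$ for all these $e$. The same applies to $\eta_-$.

If there is a band, the integral $C$ of Proposition \ref{prop_killing} is therefore independent of $e$. If there is none, the relative scale of $\eta_+$ and $\eta_-$ is determined by the homology class of a caustic, by Proposition \ref{prop_caustic}. The claim then follows from Proposition \ref{prop_liouville} and \eqref{eq_square}.

So we can choose $e\neq e'$ and normalize the generators so that $B_e=B_{e'}=B$. If $B$ is linear, put $\Psi=B$. If it is quadratic, there are functions $b$ and $b'$ on $M$ such that $B+b$ is invariant on $\{\HH=e\}$ and $B+b'$ is invariant on $\{\HH=e'\}$, and we put
$$\Psi=B+b+(b'-b)\,\frac{\HH-e}{e'-e}.$$
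On each fiber, the Poisson bracket $\{\HH,\Psi\}$ is a polynomial of degree at most $3$ that vanishes on two distinct hyperbolas. It is therefore zero. As $B\neq0$, $\Psi$ is not a polynomial in $\HH$, and Theorem \ref{theo_potential} is proven.

\end{document}
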